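\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}{Corollary}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lemm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{fact}[subsubsection]{Fact}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{rem}[subsubsection]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}

\title[Polynomials without constant term]{Polynomials without constant term over henselian and PAC fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a henselian discretely valued field is $C_1$ if and only if it is \emph{strongly} $C_1$, i.e., Chevalley's theorem holds over it for all polynomials without constant term. For $\Q_p^{ur}$ and $\overline{\F}_p(\!(t)\!)$, this removes the homogeneity assumption from Lang's theorem. The result comes with a sharp bound in the style of Warning's second theorem, and it extends to residue fields of finite transcendence degree over an algebraically closed field. The same method shows that perfect PAC fields of any characteristic are strongly $C_1$.
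\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables has a non-trivial zero. The first theorems in the subject established more than this. Call a field $K$ \emph{strongly} $C_i$ if any polynomials $f_1,\dots,f_r\in K[X_1,\dots,X_n]$ \emph{without constant term}, of degrees at most $d_1,\dots,d_r$, have a common zero in $K^n-\{0\}$ whenever $n>d_1^i+\dots+d_r^i$. The condition is due to Tsen \cite{Tsen}, and the name to Lang \cite{Lang}, who uses it for a single polynomial. There are two classical sources of examples:
\begin{itemize}
\item Finite fields are strongly $C_1$, by Chevalley \cite{Che}. Warning \cite{War} added that a system over $\F_q$ which has one zero has at least $q^{n-d}$ of them, where $d=d_1+\dots+d_r$.
\item Fields of transcendence degree $i$ over an algebraically closed field are strongly $C_i$, by Tsen and Lang.
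\end{itemize}
Whether every $C_i$ field is strongly $C_i$ is an old open question (see Chapter 27 \cite{Lor} on Tsen rank and Diophantine dimension). It already arises for the standard local examples. Lang \cite{Lang} proved that $\Q_p^{ur}$ and $\overline{\F}_p(\!(t)\!)$ are $C_1$, but his proof divides an approximate solution by a power of the uniformizer, and this requires homogeneity. The work on pseudo algebraically closed (PAC) fields is likewise about forms. Ax \cite{Ax} conjectured that perfect PAC fields are $C_1$. This was proved for fields containing an algebraically closed subfield (see \S 21.3 \cite{FJ}) and, by Koll\'ar \cite{Kol}, in characteristic $0$.

In this paper we prove the strong property for both classes of fields. We begin with an analogue of Warning's bound, in which dimension takes the place of cardinality:

\begin{Main}\label{A}
Let $\Oo$ be an excellent henselian DVR with fraction field $K$, uniformizer $\pi$ and algebraically closed residue field $k$. Let $f_1,\dots,f_r\in\Oo[X_1,\dots,X_n]$ have degrees at most $d_1,\dots,d_r$, put $d=d_1+\dots+d_r$, and let $S\subseteq\Oo^n$ be the set of common zeros. For every $j\geq1$, the image of $S$ in $(\Oo/\pi^j)^n=k^{nj}$ is a finite union of irreducible constructible sets, each of dimension at least $(n-d)j$.

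In particular, if $n>d$ and $0\in S$, then some point of $S$ has a unit coordinate. Hence $K$ is strongly $C_1$.
\end{Main}

This answers the question above for $i=1$ and all henselian discretely valued fields:

\begin{MainCor}\label{maincor}
A henselian discretely valued field is $C_1$ if and only if it is strongly $C_1$. All algebraic extensions of $\Q_p^{ur}$ and of $\overline{\F}_p(\!(t)\!)$ are strongly $C_1$.
\end{MainCor}

Since Theorem \ref{A} controls the valuation of the zero, it is compatible with approximation of the coefficients. This gives a version for all $i$:

\begin{Main}\label{B}
Let $L$ be the fraction field of an excellent henselian DVR whose residue field has transcendence degree $i$ over an algebraically closed field. Then $L$ is strongly $C_{i+1}$.
\end{Main}

In equal characteristic, one can also approach the strong property by transferring it from $k(t)^h$ to $k(\!(t)\!)$ (see \S\ref{other}). That argument works in characteristic $0$. In characteristic $p$ it assumes resolution of singularities, and in mixed characteristic there is no subfield to start from. Our proofs of the main theorems use no form of resolution.

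Our last result is a geometric statement over an arbitrary perfect field:

\begin{Main}\label{C}
Let $k$ be a perfect field and let $X\subseteq\mathbb{A}^n_k$ be defined by polynomials whose degrees add up to at most $d$. Every point of $X(k)$ lies on a geometrically integral closed $k$-subvariety $Z\subseteq X$ with $\dim Z\geq n-d$. In particular, perfect PAC fields are strongly $C_1$.
\end{Main}

The statement conjectured by Ax is the special case where $X$ is a cone and the point is its vertex. We do not settle the general question of whether $C_i$ implies strongly $C_i$, and our method does not reach local fields with finite residue field.

All three theorems rest on one inequality for the sets of solutions modulo $\pi^m$ (Proposition \ref{key}). To prove it, we multiply an irreducible set of solutions by a variable scalar $u$, take the Zariski closure, and examine it near a point where $u=\pi^j$. Working with this closure, and locally at this point, discards the solutions at infinity created by homogenization. The use of dimension theory on the digits of a solution goes back to Lang \cite{Lang}. For forms, a related comparison with the jets over the vertex was made by Ein-Musta\c{t}\u{a} \cite{EM}.

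\section*{Notation}
\begin{itemize}
\item The degree bounds $d_1,\dots,d_r$ are positive integers and $d$ is their sum.
\item For a DVR $\Oo$ with uniformizer $\pi$, we put $\Oo_m=\Oo/\pi^m$. Reduction modulo $\pi^j$ is denoted by $\rho_j$, whatever its source.
\item A DVR with fraction field $K$ is \emph{excellent} when $\widehat K/K$ is separable. This holds if $K$ is complete or has characteristic $0$.
\item For $k$ algebraically closed, $k^a$ carries the Zariski topology. The dimension of a constructible set is that of its closure. If $Y$ is closed, $\dim_yY$ is the largest dimension of an irreducible component of $Y$ through $y$.
\item A field is PAC if every geometrically integral variety over it has a rational point. The rational points are then Zariski dense.
\end{itemize}

\section{Preliminaries}
In this section and the next two, $k$ is algebraically closed.

\subsection{Dimension of fibers}
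\begin{definition}
A map $\phi:k^a\to k^b$ is \emph{algebraic} if, for some power $q$ of the characteristic exponent of $k$, the $q$-th powers of its coordinates are polynomial functions.
\end{definition}

Raising all coordinates to the $q$-th power is a homeomorphism of $k^b$. Algebraic maps are therefore continuous, and the usual dimension theory of morphisms applies to them:

\begin{fact}[see \S I.8 \cite{Mum}]\label{fiber}
Let $\phi:k^a\to k^b$ be algebraic and $Y\subseteq k^a$ be constructible.\\
$(a)$ The set $\phi(Y)$ is constructible and $\dim\phi(Y)\leq\dim Y$. If all fibers of $\phi|_Y$ have dimension at most $e$, then $\dim Y\leq\dim\phi(Y)+e$.\\
$(b)$ Suppose $Y$ is closed and irreducible, and let $y\in Y$. The fiber of $\phi|_Y$ through $y$ contains an irreducible closed set $Y'\ni y$ with
$$\dim Y'\geq\dim Y-\dim\phi(Y)\geq\dim Y-b.$$
\end{fact}

\subsection{Digits}
Let $\Oo$ be a complete DVR with uniformizer $\pi$ and residue field $k$. Let $[\,\cdot\,]:k\to\Oo$ be the inclusion of a coefficient field in equal characteristic and the Teichm\"uller map in mixed characteristic. Every $x\in\Oo$ is uniquely a sum $\sum_{a\geq0}[x_a]\pi^a$, and we call the $x_a$ its \emph{digits}. This identifies $\Oo_m^n$ with $k^{nm}$. The map $\rho_j$ forgets digits, and multiplication by $\pi^j$ shifts them. For a DVR which is not complete, we use the digits of its completion.

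\begin{Lemm}\label{digits}
For $g\in\Oo[X_1,\dots,X_n]$, the induced map $\Oo_m^n\to\Oo_m$ is algebraic.
\end{Lemm}
\begin{proof}
This is clear for $\Oo=k[\![\pi]\!]$. In mixed characteristic, $\Oo$ is an Eisenstein extension of $W(k)$ (Chapter II, \S5 \cite{Ser}). For a perfect $k$-algebra $R$, the ring $W(R)\otimes_{W(k)}\Oo$ is $\pi$-adically complete and $\pi$-torsion-free, and its reduction modulo $\pi$ is $R$. Its elements thus have unique digit expansions, functorially in $R$. Take for $R$ the perfection of the polynomial ring on $nm$ variables, and evaluate $g$ at the tuple which has these variables as its digits.
\end{proof}

\subsection{Greenberg's theorem}
\begin{fact}[Theorem 1 \cite{Gre}]\label{greenberg}
Let $\Oo$ be an excellent henselian DVR, with any residue field, and let $g_1,\dots,g_s\in\Oo[X_1,\dots,X_n]$. There is an integer $c\geq1$ with the following property. For all $j\geq1$, every $x\in\Oo^n$ with $g_1(x)\equiv\dots\equiv g_s(x)\equiv0 \bmod\pi^{cj}$ is congruent modulo $\pi^j$ to a common zero of $g_1,\dots,g_s$ in $\Oo^n$.
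\end{fact}
Greenberg's statement has two further constants, which we have absorbed into $c$.

\section{A dimension inequality}\label{keysec}

\subsection{Motivation}
There are two obvious ways of attaching a form to a polynomial without constant term: one can homogenize it, or take its part of lowest degree. A zero of either form need not produce a zero of the polynomial:
\begin{example}
Over $\Q_p^{ur}$, the polynomial $X_1^2+pX_2^4$ vanishes only at the origin. However, its lowest part $X_1^2$ vanishes at $(0,1)$, and its homogenization $X_0^2X_1^2+pX_2^4$ vanishes at $(0,1,0)$.
\end{example}
We shall homogenize nevertheless, but we only use those homogeneous solutions which are Zariski limits of affine ones.

\subsection{The inequality}
Let $\Oo$ be a DVR with residue field $k$. Fix $f_1,\dots,f_r\in\Oo[X_1,\dots,X_n]$ with $\deg f_h\leq d_h$ and put
$$V_m=\{y\in\Oo_m^n: f_1(y)=\dots=f_r(y)=0\text{ in }\Oo_m\}.$$
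By Lemma \ref{digits}, this is a closed subset of $k^{nm}$.

\begin{Prop}\label{key}
Let $1\leq j\leq m$, let $C\subseteq V_m$ be closed and irreducible, and let $y\in C$. Then
$$\dim_yV_m\ \geq\ \dim C+(n-d)j-\dim\rho_j(C).$$
\end{Prop}
\begin{proof}
Put $\delta=\dim\rho_j(C)$. Let
$$F_h=X_0^{d_h}f_h(X_1/X_0,\dots,X_n/X_0),$$
which is a form of degree $d_h$ over $\Oo$.

\emph{Step 1: Passing to a cone.} The preimage $C'\subseteq\Oo_{m+j}^n$ of $C$ is $C\times k^{nj}$, hence closed and irreducible. Consider the algebraic map
$$\mu:\Oo_{m+j}\times C'\to\Oo_{m+j}^{n+1},\qquad(u,x)\mapsto(u,ux)$$
and let $A$ be the closure of its image. The set $A$ is irreducible. Since $\mu$ is injective on the dense open set where $u$ is a unit, Fact \ref{fiber}$(a)$ gives
$$\dim A=(m+j)+\dim C+nj.$$
For $x\in C'$ we have $F_h(u,ux)=u^{d_h}f_h(x)\equiv0\bmod\pi^m$. This is a closed condition, so
\begin{equation}\label{onA}
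F_h\equiv0\bmod\pi^m\quad\text{on }A,\qquad h=1,\dots,r.
\end{equation}
Moreover, $\rho_j(A)$ is contained in the closure of the image of $\Oo_j\times\rho_j(C)$ under $(u,x)\mapsto(u,ux)$. Therefore $\dim\rho_j(A)\leq j+\delta$.

\emph{Step 2: Dividing by $\pi^j$.} Choose $y'\in C'$ above $y$. The point $z=\mu(\pi^j,y')=\pi^j\cdot(1,y')$ belongs to $A$, and $\rho_j(z)=0$. By Fact \ref{fiber}$(b)$, the set $A\cap\rho_j^{-1}(0)$ contains an irreducible closed set $B\ni z$ with
$$\dim B\geq\dim A-(j+\delta)=m+\dim C+nj-\delta.$$
Multiplication by $\pi^j$ identifies $\Oo_m^{n+1}$ with $\rho_j^{-1}(0)\subseteq\Oo_{m+j}^{n+1}$, by a shift of digits. Under this identification, $B$ corresponds to an irreducible closed set $B'\subseteq\Oo_m^{n+1}$ of the same dimension, which contains $(1,y)$. By \eqref{onA} and homogeneity, we have $\pi^{jd_h}F_h(w)=0$ in $\Oo_m$ for all $w\in B'$. Thus, on $B'$, only the last $\min(m,jd_h)$ digits of $F_h(w)$ can be non-zero.

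\emph{Step 3: Returning to the affine equations.} Let $\phi$ send $w=(w_0,\dots,w_n)$ to the tuple consisting of these last digits of $F_1(w),\dots,F_r(w)$ and of the $m$ digits of $w_0$. This is an algebraic map with at most $dj+m$ coordinates. Since $F_h(1,y)=f_h(y)=0$ in $\Oo_m$, the fiber of $\phi|_{B'}$ through $(1,y)$ is contained in $\{1\}\times V_m$. Applying Fact \ref{fiber}$(b)$ once more, we get
\[\dim_yV_m\geq\dim B'-dj-m\geq\dim C+(n-d)j-\delta.\qedhere\]
\end{proof}

\begin{cor}\label{components}
For $1\leq j\leq m$, every irreducible component $C$ of $V_m$ satisfies $\dim\rho_j(C)\geq(n-d)j$.
\end{cor}
\begin{proof}
Apply Proposition \ref{key} at a point $y\in C$ which lies on no other component, so that $\dim_yV_m=\dim C$.
\end{proof}

\section{Theorem \ref{A}}

\subsection{Proof of Theorem \ref{A}}
Let $c$ be the constant of Fact \ref{greenberg} for $f_1,\dots,f_r$ and take $m=cj$. Then $\rho_j(S)=\rho_j(V_m)$. This is the union of the sets $\rho_j(C)$, where $C$ runs over the finitely many irreducible components of $V_m$. Each $\rho_j(C)$ is irreducible and constructible, and has dimension at least $(n-d)j$ by Corollary \ref{components}.

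If $n>d$ and $0\in S$, it follows that $\rho_1(S)\subseteq k^n$ has positive dimension and hence contains a non-zero point. Finally, any polynomial over $K$ becomes integral after multiplication by a power of $\pi$, so $K$ is strongly $C_1$.\qed

\subsection{Proof of Corollary \ref{maincor}}
Let $K$ be a henselian discretely valued field which is $C_1$. We check the hypotheses of Theorem \ref{A}, by two standard arguments.

Suppose that the residue field has an extension of degree $e>1$. Let $N$ be a form over the valuation ring which lifts its norm form. Then $v(N(x))=e\cdot\min_a v(x_a)$ for $x\neq0$. The non-zero terms of $\sum_{a=0}^{e-1}\pi^aN(x^{(a)})$ therefore have distinct valuations. This is a form of degree $e$ in $e^2$ variables with no non-trivial zero, a contradiction. Hence the residue field is algebraically closed.

Excellence is automatic in characteristic $0$, so suppose that $K$ has characteristic $p$. Every form $a_0X_0^p+\dots+a_pX_p^p$ has a non-trivial zero, whence $[K:K^p]\leq p$. Thus $1,\pi,\dots,\pi^{p-1}$ is a basis of $K$ over $K^p$. It stays linearly independent over $\widehat K^p$, so $\widehat K/K$ is separable.

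By Theorem \ref{A}, the field $K$ is strongly $C_1$. The converse implication is trivial. For the last assertion, note that the coefficients of a given system lie in a finite extension of $\Q_p^{ur}$ (resp.\ $\overline{\F}_p(\!(t)\!)$), to which Theorem \ref{A} applies.\qed

\subsection{Some remarks on Theorem \ref{A}}
\begin{example}
The bound is sharp for all $n\geq d$ and all $j$. Indeed, the zero set of $X_1^d+\pi X_2^d+\dots+\pi^{d-1}X_d^d$ in $\Oo^n$ is $\{0\}\times\Oo^{n-d}$.
\end{example}

\begin{rem}
Suppose that $n>d$ and that $a\in K^n$ is a common zero. Apply Theorem \ref{A} after the substitution $X\mapsto a+\pi^\gamma X$. We find that for \emph{every} $\gamma\in\Z$ there is a common zero $x$ with $\min_h v(x_h-a_h)=\gamma$. In particular, the zero set is unbounded and has no isolated points.
\end{rem}

\section{Theorem \ref{B}}

\subsection{Approximate primitive zeros}
Fix $i\geq0$. We call a system \emph{admissible} if its polynomials have no constant term and $n>d_1^{i+1}+\dots+d_r^{i+1}$.

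\begin{definition}
Let $R$ be a ring and $\pi\in R$. The pair $(R,\pi)$ has property (P) if, for every admissible system over $R$ and every $m\geq1$, there is a solution modulo $\pi^m$ which is non-zero modulo $\pi$.
\end{definition}

\begin{Lemm}\label{scalars}
Suppose that $(R,\pi)$ has property (P), and let $R'$ be an $R$-algebra which is free of finite rank $g\geq1$. Then $(R',\pi)$ has property (P).
\end{Lemm}
\begin{proof}
Write the unknowns and the equations in a basis of $R'$. This gives a system over $R$ in $gn$ variables, with $g$ polynomials of degree at most $d_h$ for each $h$ and no constant terms. It is again admissible.
\end{proof}

\begin{Lemm}\label{gauss}
Let $\Oo$ be a complete DVR with uniformizer $\pi$ and algebraically closed residue field. Let $R$ be the completion of $\Oo[T_1,\dots,T_a]_{(\pi)}$, where $a\leq i$. Then $(R,\pi)$ has property (P).
\end{Lemm}
\begin{proof}
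We use the substitution of Tsen and Lang. Fix an admissible system and $m\geq1$. After changing the non-zero coefficients modulo $\pi^m$ and multiplying by a unit, we may assume that they lie in $\Oo[T_1,\dots,T_a]$. Say they have degree at most $b$ in each variable.

Substitute for each unknown a general polynomial over $\Oo$ of degree less than $N$ in each of $T_1,\dots,T_a$. There are now $nN^a$ unknowns in $\Oo$. The equation $f_h=0$ becomes at most $(d_hN+b)^a$ equations of degree at most $d_h$, without constant terms. Since $n>\sum_hd_h^{a+1}$, for large $N$ we have
$$nN^a>\sum_{h=1}^rd_h(d_hN+b)^a.$$
By Theorem \ref{A}, there is a solution in which some coefficient is a unit of $\Oo$. The corresponding point of $R^n$ is non-zero modulo $\pi$.
\end{proof}

\begin{Lemm}\label{cohen}
Let $l$ be a field of transcendence degree $i$ over an algebraically closed field $k$. Then $(l[\![t]\!],t)$ has property (P). If $l$ has characteristic $p$ and $\Lambda$ is a Cohen ring with residue field $l$, then $(\Lambda,p)$ has property (P).
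\end{Lemm}
\begin{proof}
Fix an admissible system and $m\geq1$. In the first case, the coefficients are congruent modulo $t^m$ to elements of $l_0[\![t]\!]$, for some finitely generated subextension $l_0/k$. If $T$ is a transcendence basis of $l_0/k$, then $l_0[\![t]\!]$ is finite free over $k(T)[\![t]\!]$, which is the completion of $k[\![t]\!][T]_{(t)}$. We conclude by Lemmas \ref{scalars} and \ref{gauss}.

In the second case, $\Lambda$ contains $W(k)$ because $k$ is perfect. Let $\mathcal B\subseteq\Lambda$ be a set of lifts of a $p$-basis of $l$. We have $l=l^{p^m}[\overline{\mathcal B}]$. By successive approximation, the coefficients of our system are therefore congruent modulo $p^m$ to integer polynomials in finitely many elements $b\in\mathcal B$ and finitely many powers $u^{p^m}$, with $u\in\Lambda$. Let $l_0$ be generated over $k$ by the residues of these $b$ and $u$.

The $\overline b$ are $p$-independent in $l_0$, so they extend to a $p$-basis of $l_0$. This $p$-basis is a separating transcendence basis of $l_0/k$ (\S26 \cite{Mat}). Lift it to a tuple $T$ in $\Lambda$ containing the chosen elements $b$. Then $\Lambda$ contains the completion $R$ of $W(k)[T]_{(p)}$. By Hensel's Lemma, it also contains a finite unramified extension $R'$ of $R$ with residue field $l_0$. The class of $u^{p^m}$ modulo $p^m$ depends only on $\overline u$, so we may take each $u$ in $R'$. Our system is thus congruent modulo $p^m$ to an admissible system over $R'$. Since $R'\cap p\Lambda=pR'$, Lemmas \ref{scalars} and \ref{gauss} again give the result.
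\end{proof}

\subsection{Proof of Theorem \ref{B}}\label{proofB}
Let $\Oo_L$ be the valuation ring, $\varpi$ a uniformizer and $l$ the residue field. By Cohen's structure theorem (\S\S28--29 \cite{Mat}), the completion $\widehat\Oo_L$ is either isomorphic to $l[\![t]\!]$ or finite free over a Cohen ring with residue field $l$. By Lemmas \ref{scalars} and \ref{cohen}, the pair $(\widehat\Oo_L,\varpi^e)$ has property (P) for some $e\geq1$. So does $(\Oo_L,\varpi^e)$, since the two rings have the same quotients modulo powers of $\varpi$. Fact \ref{greenberg}, applied with $j=e$, now shows that every admissible system over $\Oo_L$ has a zero in $\Oo_L^n-\{0\}$.\qed

\begin{cor}
Let $L$ be as in Theorem \ref{B} and let $S\subseteq L^n$ be the zero set of polynomials of degrees at most $d_1,\dots,d_r$. The Zariski closure of any non-empty subset of $S$ which is open for the valuation topology has dimension at least $n-\sum_hd_h^{i+1}$.
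\end{cor}
\begin{proof}
After translating and rescaling, we may assume that $0\in S$ and that the open set contains $S\cap\Oo_L^n$. Let $Z$ be its Zariski closure and $s=\dim Z$. Since $L$ is infinite, there are $s$ linear forms over $L$ whose common kernel meets $Z$ in a finite set. Add them to the system. After rescaling again, $0$ is the only zero of the enlarged system in $\Oo_L^n$. By \S\ref{proofB}, this system is not admissible, i.e., $n\leq s+\sum_hd_h^{i+1}$.
\end{proof}

\section{Theorem \ref{C}}

\subsection{Families of jets}
Let $k$ be perfect and let $f_1,\dots,f_r\in k[X_1,\dots,X_n]$ define $X$. We may assume that the given rational point is $0$. We apply \S\ref{keysec} with $\Oo=\overline k[\![t]\!]$, so that $V_m$ is the set of points of $X$ over $\overline k[t]/t^m$.

\begin{definition}
A \emph{family of level $m$} is an irreducible closed set $C\subseteq V_m$ which contains $0$. For $g\in\overline k[X_1,\dots,X_n]$, let $\ord_C(g)$ be the largest integer $a\leq m$ such that $g\equiv0\bmod t^a$ on $C$. We set
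$$\kappa(C)=n-\frac{\dim C}m,\qquad o_C(g)=\frac{\ord_C(g)}m,\qquad\lambda=\inf_C\kappa(C),$$
where the infimum is over all families of all levels.
\end{definition}

Note that $\{0\}$ is a family and $0\leq\lambda\leq n$.

\begin{rem}
In characteristic $0$, the number $\lambda$ is the log canonical threshold at $0$, by Musta\c{t}\u{a} \cite{Mus}. The variety $Z$ constructed below is modelled on the minimal log canonical center, and centers of this kind also underlie Koll\'ar's argument \cite{Kol}. We shall not need either interpretation.
\end{rem}

\subsection{Gluing}
The next lemma lets two points of the line collide. This is the factorization structure on spaces of jets, familiar for instance from \cite{KV}.

\begin{Lemm}\label{glue}
Let $C_1,C_2$ be families of levels $m_1,m_2$. There is a family $C$ of level $m_1+m_2$ such that $\dim C\geq\dim C_1+\dim C_2$ and
$$\ord_C(g)\geq\ord_{C_1}(g)+\ord_{C_2}(g)\quad\text{for all }g\in\overline k[X_1,\dots,X_n].$$
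\end{Lemm}
\begin{proof}
Identify $\Oo_{m_1+m_2}^n$ with the space $E$ of $n$-tuples of polynomials in $t$ of degree less than $m_1+m_2$. For $s\in\overline k^\times$, the Chinese remainder theorem shows that
$$\theta_s:E\to\Oo_{m_1}^n\times\Oo_{m_2}^n,\qquad x\mapsto\big(x(t)\bmod t^{m_1},\ x(s+t)\bmod t^{m_2}\big)$$
is a linear isomorphism. Its matrix is polynomial in $s$. Hence
$$W^\circ=\{(s,x)\in\overline k^\times\times E:\theta_s(x)\in C_1\times C_2\}$$
is isomorphic to $\overline k^\times\times C_1\times C_2$. Its closure $W\subseteq\overline k\times E$ is irreducible and contains $\overline k\times\{0\}$. Apply Fact \ref{fiber}$(b)$ to the function $s$ on $W$ at the point $(0,0)$. We get an irreducible closed set $C\ni0$ in $E$ with $\{0\}\times C\subseteq W$ and $\dim C\geq\dim C_1+\dim C_2$.

Given $g$, put $a_1=\ord_{C_1}(g)$ and $a_2=\ord_{C_2}(g)$. Since the coefficients of $g$ do not involve $t$, the polynomial $g(x(t))$ is divisible by $t^{a_1}(t-s)^{a_2}$ for all $(s,x)\in W^\circ$. The remainder on division by this monic polynomial depends polynomially on $(s,x)$, so it vanishes on all of $W$. At $s=0$ we obtain $g\equiv0\bmod t^{a_1+a_2}$ on $C$. Taking $g=f_1,\dots,f_r$ shows in particular that $C\subseteq V_{m_1+m_2}$.
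\end{proof}

\begin{cor}\label{average}
Given families $C_1,\dots,C_b$, there are families $C$ of arbitrarily large level with
$$\kappa(C)\leq\frac1b\sum_{a=1}^b\kappa(C_a)\quad\text{and}\quad o_C(g)\geq\frac1b\sum_{a=1}^bo_{C_a}(g)\ \text{ for all }g.$$
\end{cor}
\begin{proof}
Let $m_a$ be the level of $C_a$ and let $N$ be a common multiple of the $m_a$. Using Lemma \ref{glue}, glue together $N/m_a$ copies of $C_a$ for every $a$. The resulting family has level $bN$ and satisfies both inequalities.
\end{proof}

\subsection{Construction of $Z$}
Let $\fp$ be the set of all $g\in\overline k[X_1,\dots,X_n]$ for which there exists $\varepsilon>0$ with the following property: for every $\eta>0$, some family $C$ satisfies $\kappa(C)\leq\lambda+\eta$ and $o_C(g)\geq\varepsilon$. Corollary \ref{average} immediately gives:
\begin{itemize}
\item[$(*)$] For $g_1,\dots,g_b\in\fp$, there is $\varepsilon>0$ such that, for every $\eta>0$, there are families $C$ of arbitrarily large level with $\kappa(C)\leq\lambda+\eta$ and $o_C(g_a)\geq\varepsilon$ for all $a$.
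\end{itemize}

\begin{Lemm}\label{prime}
The set $\fp$ is a prime ideal, it is stable under $\mathrm{Gal}(\overline k/k)$, and $(f_1,\dots,f_r)\subseteq\fp\subseteq(X_1,\dots,X_n)$.
\end{Lemm}
\begin{proof}
For every family $C$ we have $o_C(f_h)=1$, while $o_C(g)=0$ whenever $g(0)\neq0$. We also have $o_C(g+g')\geq\min(o_C(g),o_C(g'))$ and $o_C(gg')\geq o_C(g)$. Together with $(*)$, this shows that $\fp$ is an ideal which satisfies the stated inclusions.

Next, we claim that $o_C(gg')\leq o_C(g)+o_C(g')$. Let $m$ be the level of $C$, $a=\ord_C(g)$ and $a'=\ord_C(g')$. We may assume that $a+a'<m$. The coefficient of $t^a$ in $g(x)$ and that of $t^{a'}$ in $g'(x)$ are non-zero regular functions on $C$. Their product is the coefficient of $t^{a+a'}$ in $(gg')(x)$, and it is non-zero because $C$ is irreducible. This proves the claim.

Now suppose that $gg'\in\fp$. Choose $\varepsilon>0$ and families $C_\nu$ with $\kappa(C_\nu)\to\lambda$ and $o_{C_\nu}(gg')\geq\varepsilon$. By the claim, one of the two factors, say $g$, satisfies $o_{C_\nu}(g)\geq\varepsilon/2$ for infinitely many $\nu$. Then $g\in\fp$, so $\fp$ is prime.

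Finally, $\sigma\in\mathrm{Gal}(\overline k/k)$ acts on $V_m$ by a homeomorphism fixing $0$. It therefore permutes the families, with $\kappa(\sigma C)=\kappa(C)$ and $o_{\sigma C}(\sigma g)=o_C(g)$. Hence $\sigma\fp=\fp$.
\end{proof}

Since $k$ is perfect, Galois descent shows that $\fp$ is the ideal of a geometrically integral closed $k$-subvariety $Z$, with $0\in Z\subseteq X$. Put $e=\dim Z$. We need the following standard bound:

\begin{Lemm}[cf.\ Lemma 4.3 \cite{DL}]\label{arcs}
For all $j\geq0$, the set $\rho_j(Z(\Oo))$ is constructible of dimension at most $ej$.
\end{Lemm}
\begin{proof}
Constructibility follows from Facts \ref{greenberg} and \ref{fiber}$(a)$. By induction and Fact \ref{fiber}$(a)$, it is enough to show that the fibers of $\rho_{j+1}(Z(\Oo))\to\rho_j(Z(\Oo))$ have dimension at most $e$. Let $z\in Z(\Oo)$ and $K=\overline k(\!(t)\!)$. The schematic closure of $t^{-j}(Z_K-z)$ in $\mathbb{A}^n_\Oo$ is flat over $\Oo$ with generic fiber of dimension $e$. Its special fiber thus has dimension at most $e$. The fiber over $\rho_j(z)$ is contained in a translate of this special fiber.
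\end{proof}

\subsection{Proof of Theorem \ref{C}}
It remains to prove that $e\geq n-d$. Let $g_1,\dots,g_b$ generate $\fp$. Let $\varepsilon\in(0,1]$ be given by $(*)$ and let $c$ be given by Fact \ref{greenberg} for these polynomials over $\Oo$.

Fix $\eta>0$ and take a family $C$ as in $(*)$, of level $m\geq c/\varepsilon$. Put $j=\lfloor\varepsilon m/c\rfloor$, so that $1\leq j\leq m$. All the $g_a$ vanish modulo $t^{cj}$ on $C$, whence $\rho_j(C)\subseteq\rho_j(Z(\Oo))$. By Lemma \ref{arcs}, we get $\dim\rho_j(C)\leq ej$. Proposition \ref{key}, applied at $y=0$, yields a family $C'$ of level $m$ with $\dim C'\geq\dim C+(n-d-e)j$. Therefore
$$\lambda\leq\kappa(C')\leq\lambda+\eta-(n-d-e)\frac jm.$$
Letting $m\to\infty$ gives $(n-d-e)\varepsilon/c\leq\eta$. Since $\varepsilon$ and $c$ do not depend on $\eta$, we conclude that $e\geq n-d$.

If $k$ is moreover PAC and $n>d$, then $Z(k)$ is Zariski dense in the positive-dimensional variety $Z$. It thus contains a point other than $0$, and $k$ is strongly $C_1$.\qed

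\begin{rem}
The bound is attained by the norm form of a separable extension of degree $d$, regarded as a polynomial in $n$ variables. Indeed, a geometrically irreducible $k$-subvariety of its zero locus lies in one of $d$ conjugate hyperplanes, hence in all of them. The last assertion of Theorem \ref{C} fails for general imperfect PAC fields, since a field with $[k:k^p]>p$ is not even $C_1$.
\end{rem}

\section{Other residue fields}\label{other}
\subsection{A transfer argument}
Theorem \ref{B} does not cover $\F_q(\!(t)\!)$. For comparison, we record what model theory gives for an arbitrary residue field in equal characteristic. Consider the following hypothesis:
\begin{itemize}
\item[(R)] Every reduced flat scheme of finite type over an excellent DVR has a blow-up, with nowhere dense center, which is regular and whose special fiber has strict normal crossings.
\end{itemize}
We use a special case of Theorem A of Kartas \cite{Kar}. Let $L/K$ be an extension of henselian valued fields such that the valuation ring of $K$ is an excellent DVR, the residue extension is separable and $vL/vK$ is torsion-free. Under (R), if the leading term structure $\mathrm{RV}(K)$ is existentially closed in $\mathrm{RV}(L)$, then $K$ is existentially closed in $L$. In residue characteristic $0$ this holds without assuming (R).

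\begin{Prop}
Let $k$ be strongly $C_i$. Assume that $k$ has characteristic $0$ or that (R) holds. Then $k(\!(t)\!)$ is strongly $C_{i+1}$.
\end{Prop}
\begin{proof}
The henselization $K_0=k(t)^h$ has transcendence degree $1$ over $k$, so it is strongly $C_{i+1}$ by Tsen's theorem (\cite{Tsen}, Chapter 27 \cite{Lor}). The same then holds for its ultrapowers. By Fact \ref{greenberg}, the valuation ring of $K_0$ is existentially closed in $k[\![t]\!]$. Hence $K=k(\!(t)\!)$ embeds over $K_0$, as a valued field, in an ultrapower $L$ of $K_0$. As $\mathrm{RV}(K)=\mathrm{RV}(K_0)$, the induced maps on residue fields, value groups and $\mathrm{RV}$-structures are elementary. By the theorem just quoted, $K$ is existentially closed in $L$. A non-zero solution in $L$ therefore gives one in $K$.
\end{proof}

Unlike Theorem \ref{A}, this argument gives no control on the valuation of the zero. We do not know whether every polynomial over $\F_q[\![t]\!]$ of degree $d$ in more than $d^2$ variables, without constant term, has an integral zero with a unit coordinate.

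\end{document}
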